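\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\Var}{\mathrm{Var}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Optimal exponents in Brascamp-Lieb inequalities\\ on flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Barthe, Cordero-Erausquin, Ledoux and Maurey gave a sufficient condition for Brascamp-Lieb inequalities on compact Lie groups. We replace it by a necessary and sufficient one when the functions live on flag manifolds of a real semisimple group. Poisson kernels play the part of Gaussian functions, and the best constant is either $1$ or infinite. As a special case we obtain the sharp $L^p$-$L^q$ inequality for Radon transforms between Grassmannians conjectured by Rubin, with its extremizers. We also compute the entropy factorization constant of Kac's walk on $SO(n)$, exactly on trees and within a factor $2$ on all weighted graphs.
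\end{abstract}

\tableofcontents

\section{Introduction}

The inequality of Brascamp and Lieb bounds the integral of a product of functions of linear maps by a product of Lebesgue norms. Its Euclidean theory is complete: Gaussian functions determine the best constant \cite{BL,Lieb}, and the admissible exponents form an explicit polytope \cite{CLL,BCCT}. Carlen, Lieb and Loss \cite{CLL} used the heat equation to prove a similar inequality on the sphere, and Barthe, Cordero-Erausquin, Ledoux and Maurey \cite{BCLM} turned their argument into a general criterion. For a connected compact Lie group $K$ with Haar probability measure $\mu$ and connected subgroups $G_1,\dots,G_m$, the theorem of \cite[\S 3.2]{BCLM} says that
\begin{equation}\label{eq:BL}
\int_K\prod_{i=1}^m f_i^{c_i}\,d\mu\le\prod_{i=1}^m\Big(\int_K f_i\,d\mu\Big)^{c_i}
\end{equation}
for all non-negative $G_i$-right-invariant functions $f_i$, provided that
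\begin{equation}\label{eq:old}
\sum_{i=1}^m c_iP_{\mathfrak g_i^\perp}\le \mathrm{Id}_{\mathfrak k}.
\end{equation}
Here $P_{\mathfrak g_i^\perp}$ is the orthogonal projection onto the complement of the Lie algebra of $G_i$. Bramati \cite{Br} showed that this method gives sharp exponents for certain symmetric families on spheres. Caputo and Salez \cite{CS} recovered the corresponding bounds for spheres and permutations by couplings. The case of normal subgroups was recently settled by Cowling, Li and Liang \cite{CoLL}.

Condition \eqref{eq:old} does not involve Lie brackets, and it can be far from necessary. For functions of two random subspaces $V\subset W$ of $\R^n$, of dimensions $k<\ell$, it gives only H\"older's inequality. The right statement should be
\begin{equation}\label{eq:rubin}
\|R\varphi\|_{n/k}\le\|\varphi\|_{n/\ell},
\end{equation}
where $R\varphi(W)$ is the average of $\varphi(V)$ over all $V\subset W$. For $k=1$ (dually, $\ell=n-1$) this is the inequality of Busemann-Straus and Grinberg \cite{BS,Gr}; see \cite{Ch,Dr} for its form in terms of $k$-plane transforms. For general $k$, Drury \cite{Dru} considered \eqref{eq:rubin} with an unspecified constant, and Rubin \cite[\S\S 2.2, 3.1]{Ru} conjectured the sharp form. Dann, Paouris and Pivovarov \cite{DPP} have related sharp inequalities on flag manifolds, for sections of a single set or function. The role of brackets in such estimates, without sharp constants, is the subject of \cite{TW,St}.

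In this paper we determine all the exponents in \eqref{eq:BL} when the $K/G_i$ are quotients of a real semisimple group by standard parabolic subgroups. In this setting \eqref{eq:old} asks that a certain weight $w_\beta$ be at most $1$ for every positive root $\beta$. We show that the exact condition is that the single vector $\sum_\beta m_\beta(1-w_\beta)\beta$, where $m_\beta$ is the multiplicity, be a non-negative combination of simple roots. This covers centralizers of elements of a Weyl chamber in any compact group, and intervals of coordinates in $SO(n)$. It contains \eqref{eq:rubin}.

We do not run the heat equation on $K$. We use the Laplacian of the non-compact symmetric space $G/K$, for which all the integrals in \eqref{eq:BL} are harmonic functions, together with a maximum principle. Summing second variations over conformal directions is an idea of Lawson and Simons \cite{LS}. It was applied to sharp integral inequalities by Frank and Lieb \cite{FL}, and combined with subcritical exponents by Hang and Yang \cite{HY}. Our version needs neither existence of extremizers nor any prior bound.

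For arbitrary blocks of coordinates in $SO(n)$ our results are not complete. We give a necessary condition which we expect to be sufficient. Beyond intervals, we prove this for Kac's walk on trees, and up to a factor $2$ for Kac's walk on any graph.

The paper is organized as follows. Section~\ref{sec:abs} states the main theorem and proves that its condition is necessary. Section~\ref{sec:two} treats two functions, and Section~\ref{sec:ent} deduces the general case through entropy. Section~\ref{sec:SO} is devoted to $SO(n)$.

\section{The general framework: Poisson kernels and the root condition}\label{sec:abs}

We refer to \cite{He,Kn} for the standard facts recalled here. Let $G=KAN$ be a connected semisimple Lie group with finite center, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and let $M$ be the centralizer of $A$ in $K$. A multiple of the Killing form makes $\mathfrak p$ Euclidean and identifies $\mathfrak a^*$ with $\mathfrak a\subset\mathfrak p$. Let $\Sigma^+$ be the set of positive restricted roots, $m_\beta$ their multiplicities and $\Pi$ the set of simple roots. We write $[\lambda]_\alpha$ for the coefficient of $\alpha\in\Pi$ in $\lambda\in\mathfrak a$.

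For $S\subset\Pi$, let $P_S\supset MAN$ be the parabolic subgroup whose Levi factor has simple roots $\Pi\setminus S$. Set
$$K_S=K\cap P_S,\qquad X_S=G/P_S=K/K_S,\qquad \kappa_S=\sum_{\beta\in\Sigma^+\setminus\,\mathrm{span}(\Pi\setminus S)}m_\beta\,\beta .$$
Thus $X:=X_\Pi=K/M$ is the full flag manifold and $\kappa_\Pi=2\rho$. Functions on $X_S$ are viewed as functions on $X$ or on $K$, and $\mu$ is the $K$-invariant probability measure on any of these spaces. We use three properties.
\begin{itemize}
\item[(R1)] $\langle\kappa_S,\alpha\rangle>0$ for $\alpha\in S$, and $\langle\kappa_S,\alpha\rangle=0$ for $\alpha\in\Pi\setminus S$.
\item[(R2)] $0\le[\kappa_S]_\alpha\le[2\rho]_\alpha$, with equality on the right if $\alpha\in S$.
\item[(R3)] Let $G_T$ be the semisimple part of the Levi factor of $P_T$. For $S\subset\Pi\setminus T$, the fibers of $X_{T\cup S}\to X_T$ are copies of the flag manifold of type $S$ of $G_T$, and the associated sum of roots is $\kappa_{T\cup S}-\kappa_T$.
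\end{itemize}

Define $H(g)\in\mathfrak a$ by $g\in Ke^{H(g)}N$. For $\lambda\in\mathfrak a$ and $x=uM\in X$, put
$$b_\lambda(g,x)=-\langle\lambda,H(g^{-1}u)\rangle,\qquad \Lambda_\lambda(x)=\mathrm{Ad}(u)\lambda\in\mathfrak p .$$
Then $b_\lambda(gg',x)=b_\lambda(g,x)+b_\lambda(g',g^{-1}x)$. Both $b_{\kappa_S}(g,\cdot)$ and $\Lambda_{\kappa_S}$ are functions on $X_S$, and the \emph{Poisson kernel} $e^{b_{\kappa_S}(g,\cdot)}$ is the density of $g_*\mu$ on $X_S$. As a function of $gK\in G/K$, the cocycle $b_\lambda(\cdot,x)$ vanishes at the origin $o$, and
\begin{equation}\label{eq:busemann}
\nabla b_\lambda(o,x)=\Lambda_\lambda(x),\qquad \Delta b_\lambda=-\langle2\rho,\lambda\rangle .
\end{equation}

\begin{theorem}\label{th:main}
Let $S_1,\dots,S_m\subset\Pi$ and $c_1,\dots,c_m>0$. The following are equivalent.
\begin{itemize}
\item[(i)] Inequality \eqref{eq:BL} holds for all non-negative measurable functions $f_i$ on $X_{S_i}$.
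\item[(ii)] Inequality \eqref{eq:BL} holds up to a constant independent of $g\in G$ for the Poisson kernels $f_i=e^{b_{\kappa_{S_i}}(g,\cdot)}$.
\item[(iii)] \emph{(Root condition)} $\sum_i c_i[\kappa_{S_i}]_\alpha\le[2\rho]_\alpha$ for every $\alpha\in\Pi$.
\end{itemize}
\end{theorem}

Clearly (i) implies (ii). The next step is the easy half of the Helgason-Johnson description of bounded spherical functions.

\begin{proof}[Proof that (ii) implies (iii)]
Let $\lambda=\sum c_i\kappa_{S_i}$ and $g=e^{tY}$, with $Y$ in the closed positive chamber. The right-hand side of \eqref{eq:BL} is $1$. The left-hand side is
$$\int e^{b_{\lambda-2\rho}(g,\cdot)}\,d(g_*\mu)=\int_K e^{\langle\lambda-2\rho,H(gu)\rangle}\,d\mu(u).$$
If $u=\bar n\,m\,a\,n$ lies in the open Bruhat cell, then $H(gu)=H(g\bar ng^{-1})+tY+\log a$, and $g\bar ng^{-1}$ stays bounded as $t\to+\infty$. So $H(gu)=tY+O(1)$ on a compact set of positive measure. Hence $\langle\lambda-2\rho,Y\rangle\le0$ for all such $Y$, which is (iii).
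\end{proof}

The implication from (iii) to (i) occupies the next two sections. Let us first compare with \cite{BCLM}.

\begin{corollary}\label{cor:lie}
Let $K$ be a connected compact Lie group. Let $G_1,\dots,G_m$ be the centralizers of elements $Y_1,\dots,Y_m$ of a closed Weyl chamber, and set $w_\beta=\sum_{i:\,\beta(Y_i)\ne0}c_i$. Then \eqref{eq:BL} holds for all non-negative $G_i$-right-invariant functions if and only if $\sum_{\beta>0}(1-w_\beta)\beta$ is a non-negative combination of simple roots.
\end{corollary}

\begin{proof}
The $G_i$ contain the center, so we may assume that it is trivial. Apply Theorem~\ref{th:main} to the complexification of $K$. All multiplicities equal $2$, and $G_i=K_{S_i}$ with $S_i=\{\alpha\in\Pi;\ \alpha(Y_i)\neq0\}$.
\end{proof}

\begin{remark}
For a bi-invariant metric, \eqref{eq:old} means here that $w_\beta\le1$ for every $\beta$. If $K$ is simple and the $Y_i$ are non-zero, the highest root turns this into $\sum c_i\le1$, which is H\"older's condition. Since \eqref{eq:old} is equivalent to the local form of \eqref{eq:BL} along the heat semigroup of $K$ \cite[\S\S 2, 3.1]{BCLM}, the new exponents cannot be reached through that local form.
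\end{remark}

\section{The case of two functions}\label{sec:two}

Fix two distinct simple roots $\alpha_1,\alpha_2$, and write $\kappa_i=\kappa_{\{\alpha_i\}}$ and $\kappa=\kappa_{\{\alpha_1,\alpha_2\}}$. By (R1) there are unique $c_1,c_2>0$ with
\begin{equation}\label{eq:crit}
\kappa=c_1\kappa_1+c_2\kappa_2 .
\end{equation}
Taking coefficients of $\alpha_1$ and $\alpha_2$ and using (R2) gives $c_i\le1\le c_1+c_2$.

\begin{proposition}\label{prop:two}
With these exponents, \eqref{eq:BL} holds for all non-negative measurable $f_i$ on $X_{\{\alpha_i\}}$, $i=1,2$.
\end{proposition}

We adopt the following notation. If a functional $\Theta$ satisfies $\Theta(f\circ u)=\Theta(f)$ for $u\in K$, then $g\mapsto\Theta(f\circ g)$ is a function on $G/K$. We denote its gradient and Laplacian at $o$ by $\nabla\Theta(f)$ and $\Delta\Theta(f)$. Since $G$ acts by isometries, its Laplacian at $gK$ is $\Delta\Theta(f\circ g)$, and similarly for the length of its gradient. For $F$ on $X_S$ we have $\int F\circ g\,d\mu=\int Fe^{b_{\kappa_S}(g,\cdot)}d\mu$, and $\langle\kappa_S,2\rho-\kappa_S\rangle=0$ by (R1). So \eqref{eq:busemann} gives
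\begin{equation}\label{eq:harm}
\nabla\int F\,d\mu=\int F\Lambda_{\kappa_S}\,d\mu,\qquad\Delta\int F\,d\mu=0 .
\end{equation}

\subsection{A superharmonic Sobolev norm}

\begin{lemma}\label{lem:Q}
There are a $K$-invariant non-negative quadratic form $\cQ$ on $C^\infty(X)$, vanishing on constants, and constants $a,C>0$ with the following properties, where $\|f\|_*^2=\int f^2d\mu+\cQ(f)$.
\begin{itemize}
\item[(a)] The function $g\mapsto\cQ(f\circ g)$ is smooth, $\Delta\cQ\le-a\cQ$ and $|\nabla\cQ|\le C\cQ$.
\item[(b)] $\Var_\mu(f)\le C\cQ(f)$.
\item[(c)] $\|hf\|_*\le C\|h\|_{C^1}\|f\|_*$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\alpha\in\Pi$. Let $T=\Pi\setminus\{\alpha\}$ and $q=m_\alpha+2m_{2\alpha}$, so that $2\rho=\kappa_T+q\alpha$. For $x\ne y$ in the same fiber of $X\to X_T$, set
$$\delta(x,y)=\exp\Big(-\tfrac12\sup_{g\in G}\big[b_\alpha(g,x)+b_\alpha(g,y)\big]\Big)\le1 .$$
The fiber is the sphere at infinity of the rank one symmetric space of $G_T$. The supremum can be computed in $G_T$, and $\delta$ is the usual visual metric \cite{Bo}. It is a multiple of the chordal distance for real hyperbolic spaces, and is equivalent to the Carnot-Carath\'eodory distance otherwise. In particular, $\delta$ dominates a multiple of the Riemannian distance, and $\delta$-balls of radius $r$ have measure $O(r^q)$ in the fiber.

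Let $\sigma$ be the law of $(uM,usM)$, where $u\in K$ and $s\in K_T$ are independent and uniform. Define
$$\cQ_\alpha(f)=\int|f(x)-f(y)|^2\,\delta(x,y)^{-q-\frac12}\,d\sigma(x,y),\qquad\cQ=\sum_{\alpha\in\Pi}\cQ_\alpha .$$
Since $\delta^{2-q-\frac12}$ is integrable on fibers, $\cQ$ is finite on smooth functions and (c) holds.

The cocycle identity gives $\delta(g^{-1}x,g^{-1}y)=\delta(x,y)\,e^{\frac12(b_\alpha(g,x)+b_\alpha(g,y))}$. The conditional densities of $g_*\mu$ on the fibers are $e^{qb_\alpha(g,\cdot)}$, so $g_*\sigma$ has density $e^{b_{\kappa_T}(g,x)+qb_\alpha(g,x)+qb_\alpha(g,y)}$ with respect to $\sigma$. Therefore $\cQ_\alpha(f\circ g)$ is obtained by inserting in the integral defining $\cQ_\alpha(f)$ the factor $e^{B}$, where
$$B=b_{\kappa_T}(g,x)+t\,b_\alpha(g,x)+t\,b_\alpha(g,y),\qquad t=\tfrac q2-\tfrac14>0 .$$
The vector $\Lambda_{\kappa_T}(x)=\Lambda_{\kappa_T}(y)$ is orthogonal to $\Lambda_\alpha(x)$ and to $\Lambda_\alpha(y)$. By \eqref{eq:busemann}, at $o$,
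$$|\nabla B|^2+\Delta B\le\big(|\kappa_T|^2+4t^2|\alpha|^2\big)-\big(|\kappa_T|^2+2tq|\alpha|^2\big)=-t|\alpha|^2 .$$
As $|\nabla B|$ is bounded, (a) follows.

For (b), view $f$ on $K$ and let $\omega(s)=\|f(\cdot\,s)-f\|_2$. This function is subadditive and symmetric on $K$, and $\int_{K_T}\omega^2\le\cQ_\alpha(f)$. Averaging $\omega(s)\le\omega(s')+\omega(s'^{-1}s)$ over $s'\in K_T$ gives $\omega\le2\cQ_\alpha(f)^{1/2}$ on $K_T$. By the Bruhat decomposition, each element of $K$ is a product of a bounded number of elements of the groups $K_{\Pi\setminus\{\alpha\}}$. Hence $\Var_\mu(f)=\frac12\int_K\omega^2\le C\cQ(f)$.
\end{proof}

\subsection{The maximum principle}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
By approximation it suffices to consider pairs $f=(f_1,f_2)$ of smooth positive functions. Set
$$\Psi_\tau(f)=\log\int f_1^{\tau c_1}f_2^{\tau c_2}\,d\mu-\sum_i\tau c_i\log\int f_i\,d\mu,\qquad
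\cP(f)=\sum_ic_i\log\frac{\|f_i\|_*^2}{(\int f_i\,d\mu)^2}\ge0 .$$
H\"older's inequality gives $\Psi_{\tau_0}\le0$ for $\tau_0=1/(c_1+c_2)\in[\frac12,1]$. We may assume $\tau_0<1$. Fix $\tau_*\in(\tau_0,1)$. We will find $\theta_0\in(0,1/16]$ such that
\begin{equation}\label{eq:step}
\tau_0\le\tau<\tau'\le\min(\tau+\theta_0,\tau_*)\quad\text{and}\quad\Psi_\tau\le0\qquad\Longrightarrow\qquad\Psi_{\tau'}\le0 .
\end{equation}
Finitely many steps then give $\Psi_{\tau_*}\le0$, and letting $\tau_*\to1$ proves the proposition. Below, $C$ denotes constants depending only on $G$ and $\tau_*$.

\smallskip
\emph{Step 1: an almost maximal pair.} Normalize $\int f_i=1$ and apply $\Psi_\tau\le0$ to the functions $f_i^{r}$, where $r=\tau'/\tau\in[1,2]$. Since $\int f_i^r\le(\int f_i^2)^{r-1}$, we get
\begin{equation}\label{eq:apriori}
\Psi_{\tau'}\le\theta_0\,\cP .
\end{equation}
For $0<\gamma\le\theta_0$, the functional
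$$U=\Psi_{\tau'}-\gamma\cP-\tfrac12\gamma^2\cP^2$$
is thus bounded above. Its supremum $U^*$ is at least $U(1,1)=0$. Choose $f^0$ with $U(f^0)>U^*-\gamma^2$, and maximize $U(f^0\circ g)-\gamma^2\,\mathrm{dist}(o,gK)^2$ over the closed unit ball of $G/K$. The maximum is not attained on the boundary, where the values are at most $U^*-\gamma^2$. At an interior maximum, the pair $f=f^0\circ g$ satisfies
\begin{equation}\label{eq:almost}
U(f)>U^*-\gamma^2,\qquad\Delta U(f)\le C\gamma^2 .
\end{equation}
Put $p=\gamma+\gamma^2\cP(f)$. From \eqref{eq:apriori} and $U(f)>-\gamma^2$ we see that either $\cP(f)\le\gamma$ or $\gamma^2\cP(f)\le2\theta_0$. In both cases
$$\gamma\le p\le4\theta_0\le\tfrac14 .$$

\smallskip
\emph{Step 2: the pair is almost centered.} Let $F=f_1^{\tau'c_1}f_2^{\tau'c_2}$ and $\nu=F\mu/\int F\,d\mu$. By \eqref{eq:harm},
$$v:=\nabla\log\int F\,d\mu=\int\Lambda_\kappa\,d\nu .$$
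We claim that $|v|\le Cp$. For $g\in G$, let
\begin{equation}\label{eq:push}
f_i^g=(f_i\circ g)\,e^{b_{\kappa_i}(g^{-1},\cdot)}
\end{equation}
be the density of $(g^{-1})_*(f_i\mu)$. It has the same integral as $f_i$. By \eqref{eq:crit}, the change of variables $y=gx$ and the identity $b_\kappa(g^{-1},g^{-1}y)=-b_\kappa(g,y)$,
\begin{equation}\label{eq:gain}
\Psi_{\tau'}(f^g)-\Psi_{\tau'}(f)=\log\int e^{(1-\tau')b_\kappa(g,y)}\,d\nu(y).
\end{equation}
If $v\ne0$, take $g=\exp(\gamma v/|v|)$. By Jensen's inequality and \eqref{eq:busemann}, the right-hand side of \eqref{eq:gain} is at least $(1-\tau_*)\gamma|v|-C\gamma^2$. On the other hand, $\|f_i\circ g\|_*\le e^{C\gamma}\|f_i\|_*$ by Lemma~\ref{lem:Q}(a) and \eqref{eq:harm}, and the exponential factor in \eqref{eq:push} is within $C\gamma$ of $1$ in $C^1$ norm. Lemma~\ref{lem:Q}(c) then gives $\cP(f^g)\le\cP(f)+C\gamma$. Hence
$$\gamma^2>U(f^g)-U(f)\ge(1-\tau_*)\gamma|v|-C\gamma p,$$
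and the claim follows.

\smallskip
\emph{Step 3: the pair is almost constant.} Let $v_i=\nabla\log\int f_i\,d\mu$ and $\eta_i=\cQ(f_i)/\|f_i\|_*^2$. A positive harmonic function $h$ satisfies $\Delta\log h=-|\nabla\log h|^2$. So \eqref{eq:harm} and Lemma~\ref{lem:Q}(a) yield
$$\Delta\Psi_{\tau'}=-|v|^2+\tau'\sum_ic_i|v_i|^2,\qquad\Delta\cP\le\sum_ic_i\big(2|v_i|^2-a\eta_i\big),\qquad|\nabla\cP|\le C .$$
Since $2p\le\frac12\le\tau'$, the terms $|v_i|^2$ have a favorable sign, and
$$\Delta U=\Delta\Psi_{\tau'}-p\,\Delta\cP-\gamma^2|\nabla\cP|^2\ge-|v|^2+ap\sum_ic_i\eta_i-C\gamma^2 .$$
Together with \eqref{eq:almost} and Step 2, this gives $p\,\eta_i\le Cp^2$, that is $\eta_i\le Cp$. By Lemma~\ref{lem:Q}(b),
$$\Big(\int f_i\,d\mu\Big)^2=\|f_i\|_*^2-\cQ(f_i)-\Var_\mu(f_i)\ge(1-Cp)\|f_i\|_*^2 .$$
Recall that $p\le4\theta_0$. If $\theta_0$ is small enough, in terms of $G$ and $\tau_*$ only, we obtain $\cP(f)\le Cp\le1$. Then $p\le2\gamma$, so $\cP(f)\le C\gamma$, and
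$$U^*\le\gamma^2+\theta_0\cP(f)\le C\gamma .$$
Thus every pair $h$ satisfies $\Psi_{\tau'}(h)\le C\gamma+\gamma\cP(h)+\frac12\gamma^2\cP(h)^2$. Letting $\gamma\to0$ proves \eqref{eq:step}.
\end{proof}

\section{Entropy of marginals}\label{sec:ent}

For a bounded probability density $f$ on $X$, let $f_S$ be its marginal on $X_S$ and $D_S=\int f_S\log f_S\,d\mu\ge0$. By the duality of Carlen and Cordero-Erausquin \cite{CC}, statement (i) of Theorem~\ref{th:main} is equivalent to
\begin{equation}\label{eq:ent}
\sum_ic_iD_{S_i}\le D_\Pi\qquad\text{for all such }f.
\end{equation}
By the chain rule, $D_{T\cup S}-D_T$ is the average entropy of the conditional marginals on the fibers of $X_{T\cup S}\to X_T$. In view of (R3), a linear inequality between the $D_S$ which is valid for $G_T$ therefore gives the same inequality between the $D_{T\cup S}-D_T$ for $G$.

We abbreviate $S\cup\{\alpha\}$ to $S\alpha$, and $D_{\{\alpha\}},\kappa_{\{\alpha\}}$ to $D_\alpha,\kappa_\alpha$. An inequality between entropies is called \emph{balanced} if it becomes an identity when each $D_S$ is replaced by $\kappa_S$. Let $\alpha,\beta\notin T$ be distinct. Proposition~\ref{prop:two} for $G_T$, in entropy form and applied to the marginal of type $\{\alpha,\beta\}$, gives a balanced inequality
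$$c\,(D_{T\beta}-D_T)+c'(D_{T\alpha}-D_T)\le D_{T\alpha\beta}-D_T$$
with $c>0$ and $c+c'\ge1$. We rewrite it as
\begin{equation}\label{eq:three}
D_{T\beta}\le\frac{c+c'-1}{c}\,D_T-\frac{c'}{c}\,D_{T\alpha}+\frac1c\,D_{T\alpha\beta}.
\end{equation}

\begin{lemma}\label{lem:split}
For every $S\subset\Pi$ and $\alpha\in\Pi$ there is a balanced inequality
$$D_S\le z\,D_\alpha+\sum_{T\ni\alpha}y_T\,(D_T-D_\alpha),\qquad z\in\R,\quad y_T\ge0,$$
valid for all $f$.
\end{lemma}

\begin{proof}
This is trivial if $\alpha\in S$. Otherwise, consider a chain $\emptyset=T_0\subset T_1\subset\dots\subset T_r=S$ with $|T_j|=j$. The coefficient of $D_T$ in \eqref{eq:three} is non-negative and $D_\emptyset=0$. So we may iterate \eqref{eq:three} down the chain, and obtain a balanced inequality $D_S\le\sum_{j=0}^ry_jD_{T_j\alpha}$ with real coefficients. By (R1) the vectors $\kappa_{T_j\alpha}$ are linearly independent, so the $y_j$ are determined by $\kappa_S=\sum y_j\kappa_{T_j\alpha}$.

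It remains to choose the chain so that $y_j\ge0$ for $j\ge1$. Start from $T_r=S$ and $\lambda_r=\kappa_S$. Suppose that $\langle\lambda_j,\beta\rangle$ is non-negative for $\beta\in T_j$ and zero for $\beta\notin T_j\alpha$. Let $y_j\ge0$ be the minimum of $\langle\lambda_j,\beta\rangle/\langle\kappa_{T_j\alpha},\beta\rangle$ over $\beta\in T_j$. Remove a minimizer from $T_j$ to get $T_{j-1}$, and put $\lambda_{j-1}=\lambda_j-y_j\kappa_{T_j\alpha}$. The same property then holds at level $j-1$. At the end, $\lambda_0$ is a multiple of $\kappa_\alpha$, as required.
\end{proof}

We can now split the problem along a saturated constraint, much as one splits along a critical subspace in \cite{CLL,BCCT}.

\begin{proof}[Proof that (iii) implies (i) in Theorem~\ref{th:main}]
We prove \eqref{eq:ent} by induction on $|\Pi|$. There is nothing to prove if all the $S_i$ are empty. Otherwise, since entropies are non-negative, we may multiply the $c_i$ by a common factor at least $1$ and assume that (iii) is an equality for some $\alpha$. Apply Lemma~\ref{lem:split} to each $S_i$ and sum with weights $c_i$. We get
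$$\sum_ic_iD_{S_i}\le z\,D_\alpha+\sum_{T\ni\alpha}y_T(D_T-D_\alpha),\qquad
\sum_ic_i\kappa_{S_i}=z\,\kappa_\alpha+\sum_{T\ni\alpha}y_T(\kappa_T-\kappa_\alpha),$$
with $y_T\ge0$. Comparing coefficients of $\alpha$ by means of (R2) shows that $z=1$. Hence
$$(2\rho-\kappa_\alpha)-\sum_{T\ni\alpha}y_T(\kappa_T-\kappa_\alpha)=2\rho-\sum_ic_i\kappa_{S_i}$$
is a non-negative combination of the roots in $\Pi\setminus\{\alpha\}$. By (R3), this is the root condition for the exponents $y_T$ and the group $G_{\{\alpha\}}$, whose rank is smaller. The induction hypothesis gives $\sum y_T(D_T-D_\alpha)\le D_\Pi-D_\alpha$, and \eqref{eq:ent} follows.
\end{proof}

\section{Calculations in $SO(n)$}\label{sec:SO}

For a partition $\cB$ of $\{1,\dots,n\}$, let $SO(\cB)=\prod_{B\in\cB}SO(B)$, where $SO(B)$ acts on the coordinates in $B$. Given partitions $\cB_1,\dots,\cB_m$, we study \eqref{eq:BL} with $G_i=SO(\cB_i)$. This includes functions of the restriction $u_{|E}$ or of the image $u(E)$, for coordinate subspaces $E$, as in \cite[\S 3.2.1]{BCLM}. Let $w_{ab}$ be the sum of the $c_i$ such that $a$ and $b$ lie in different blocks of $\cB_i$. Condition \eqref{eq:old} says that $w_{ab}\le1$ for all $a<b$.

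\subsection{Intervals of coordinates}

When the blocks are intervals, the condition $w_{ab}\le1$ is needed only on average across each cut.

\begin{theorem}\label{th:SO}
Assume that all blocks of the $\cB_i$ are intervals. Then \eqref{eq:BL} holds on $SO(n)$ for all non-negative $SO(\cB_i)$-right-invariant functions if and only if
\begin{equation}\label{eq:cut}
\sum_{a\le k<b}w_{ab}\le k(n-k)\qquad\text{for }k=1,\dots,n-1 .
\end{equation}
If \eqref{eq:cut} fails, the inequality fails with any constant.
\end{theorem}

\begin{proof}
Take $G=SL_n(\R)$, with positive roots $e_a-e_b$, $a<b$, and index the simple root $e_k-e_{k+1}$ by $k$. Let $S_i$ be the set of $k$ such that $\cB_i$ separates $k$ from $k+1$. Then \eqref{eq:cut} is the root condition and $K_{S_i}=M\cdot SO(\cB_i)$. Theorem~\ref{th:main} gives the necessity, and the sufficiency for $M$-invariant functions.

The group $M$ of diagonal sign matrices is the direct product of $n-1$ groups of order two, the $k$-th of which changes the signs of $e_k$ and $e_{k+1}$. For fixed $u$, the function $s\mapsto f_i(us)$ on $M$ depends only on the factors $k\in S_i$. By \eqref{eq:cut}, $\sum_{i:\,k\in S_i}c_i\le1$ for each $k$. This is the hypothesis of Finner's inequality on product spaces \cite{Fi}, which gives
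$$\int_M\prod_if_i(us)^{c_i}\,ds\le\prod_i\Big(\int_Mf_i(us)\,ds\Big)^{c_i}.$$
The averages on the right are $K_{S_i}$-invariant in $u$, and Theorem~\ref{th:main} applies to them.
\end{proof}

Here are two examples.
\begin{itemize}
\item \emph{Flags.} Let $0=k_0<k_1<\dots<k_{r+1}=n$ and $S=\{k_1,\dots,k_r\}$. Pairing with simple roots shows that $\kappa_S=\sum_j\frac{k_{j+1}-k_{j-1}}n\kappa_{k_j}$. So a uniform flag $V_1\subset\dots\subset V_r$ with $\dim V_j=k_j$ satisfies
\begin{equation}\label{eq:flag}
\mathbb E\prod_{j=1}^r\varphi_j(V_j)\le\prod_{j=1}^r\|\varphi_j\|_{n/(k_{j+1}-k_{j-1})}.
\end{equation}
For complete flags the optimal common exponent is $n/2$, whereas \eqref{eq:old} gives $n-1$.
\item \emph{Two blocks of columns.} For a function of the first $k$ columns and a function of the last $k$ columns, with $2k\le n$, the optimal common exponent is $n/(n-k)$, whereas \eqref{eq:old} gives $2$.
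\end{itemize}

\subsection{Radon transforms between Grassmannians}

We write $\det(A|_V)$ for the determinant, in an orthonormal basis, of the restriction of a quadratic form $A$ to $V$.

\begin{theorem}\label{th:radon}
Inequality \eqref{eq:rubin} holds for all $1\le k<\ell<n$. For a non-negative $\varphi\in L^{n/\ell}$, equality holds if and only if $\varphi(V)=c\,\det(A|_V)^{-\ell/2}$ almost everywhere, with $c\ge0$ and $A$ positive definite.
\end{theorem}

By \cite[\S 3.1]{Ru}, this also gives the conjectured norm of the transform between affine Grassmannians. In that picture our extremizers carry a Jacobian factor, depending on the direction of the plane, which is absent from the formula proposed in \cite{Ru}.

\begin{proof}
The inequality is dual to \eqref{eq:flag} with $r=2$, that is, to Proposition~\ref{prop:two} with $c_1=\ell/n$ and $c_2=(n-k)/n$. Using the trace scalar product on $\mathfrak p$, and with $A=(g\,{}^tg)^{-1}$, we have
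$$b_{\kappa_1}(g,V)=-\tfrac n2\log\det(A|_V),\qquad\Lambda_1:=\Lambda_{\kappa_1}=nP_V-k\,\mathrm{Id},\qquad\Lambda_2:=\Lambda_{\kappa_2}=nP_W-\ell\,\mathrm{Id},$$
where $\kappa_1,\kappa_2$ correspond to $V,W$ as in Section~\ref{sec:two}. By \eqref{eq:gain} at exponent $1$, the maps \eqref{eq:push} preserve extremal pairs. Starting from constants, we find that the stated functions are extremal.

Conversely, let $\varphi$ be extremal with $\|\varphi\|_{n/\ell}=1$. Put $f_1=\varphi^{n/\ell}$ and $f_2=(R\varphi)^{n/k}$. Then $\nu=f_1^{c_1}f_2^{c_2}\mu$ is a probability measure on flags.

We first center $\nu$. Let $\det A=1$ and $t=\log\|A\|$. We have $\log\det(A|_V)\ge-Ct$. We also have $\log\det(A|_V)\ge t/C+2\log|\pi(V)|$, where $\pi$ is the Pl\"ucker coordinate associated with the top $k$ eigenvectors of $A$. Since $\nu$ is absolutely continuous, $\nu(|\pi|<\varepsilon)\to0$ as $\varepsilon\to0$, uniformly in $A$. The same holds for $W$. Hence $g\mapsto\int b_\kappa(g,\cdot)\,d\nu$ tends to $-\infty$ at infinity and attains its maximum. After applying \eqref{eq:push} with a maximizer, we may assume that $\int\Lambda\,d\nu=0$, where $\Lambda=c_1\Lambda_1+c_2\Lambda_2$. We keep the notation $\varphi=f_1^{c_1}$; equality in H\"older's inequality shows that still $f_2=(R\varphi)^{n/k}$. It suffices to prove that $f_1=1$.

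Apply \eqref{eq:BL} to $f_ie^{t\psi_i}$, with $\psi_1(V)$ and $\psi_2(W)$ bounded, and expand at $t=0$. The first order shows that the marginals of $\nu$ are $f_i\mu$. The second order gives
$$c_1\Var_\nu(\psi_1)+c_2\Var_\nu(\psi_2)-\Var_\nu(c_1\psi_1+c_2\psi_2)\ge0 .$$
Sum this over the pairs of corresponding matrix entries of $(\Lambda_1,\Lambda_2)$. Since $\langle\Lambda,\Lambda_i\rangle=|\Lambda_i|^2$ pointwise, the sum equals $-\sum c_i|\int\Lambda_i\,d\nu|^2$. So these means vanish, and each pair of entries lies in the kernel of the above non-negative quadratic form. Polarizing against $(0,\psi_2)$ gives $\mathbb E_\nu[\Lambda\,|\,W]=\Lambda_2$, which means that
\begin{equation}\label{eq:iso}
\int_{V\subset W}\varphi(V)\,P_V\,dV=\frac k\ell\,R\varphi(W)\,P_W\qquad\text{for almost every }W.
\end{equation}

We claim that \eqref{eq:iso} forces $R\varphi$ to be constant. Its solutions form a closed rotation-invariant subspace of $L^1$, so by convolution on $SO(n)$ it is enough to treat smooth solutions. Then $L_Y\varphi(V)=\frac d{dt}\big|_{t=0}\varphi(e^{tY}V)$ is also a solution, for each $Y\in so(n)$. Put $\xi(\varphi)=\sum_Y(L_Y\varphi)\,Y$, the sum being over an orthonormal basis. This matrix is orthogonal to the Lie algebra of the stabilizer of $V$, so $P_{V^\perp}\xi(\varphi)P_{V^\perp}=0$. In particular $P_{W^\perp}\xi(\varphi)P_V=P_{W^\perp}\xi(\varphi)$ for $V\subset W$. Write \eqref{eq:iso} for $L_Y\varphi$, multiply on the left by $P_{W^\perp}Y$, and sum over $Y$. As $R$ commutes with rotations, we get
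$$P_{W^\perp}\,\xi(R\varphi)=\frac k\ell\,P_{W^\perp}\,\xi(R\varphi)\,P_W .$$
Since $k<\ell$, the off-diagonal blocks of the antisymmetric matrix $\xi(R\varphi)$ vanish. So do its diagonal blocks, and the claim follows.

Thus $f_2=1$. The first marginal of $\nu$ is then $f_1^{c_1}=f_1$, so $f_1\in\{0,1\}$. As $\int f_1\,d\mu=1$, we conclude that $f_1=1$.
\end{proof}

\subsection{General blocks and Kac's walk}

\begin{proposition}\label{prop:metric}
Let the partitions $\cB_i$ be arbitrary. If \eqref{eq:BL} holds up to a constant, then
\begin{equation}\label{eq:metric}
\sum_{a<b}w_{ab}\,d_{ab}\le\sum_{a<b}d_{ab}\qquad\text{for every pseudometric $d$ on }\{1,\dots,n\}.
\end{equation}
\end{proposition}

\begin{proof}
For $0<\varepsilon<1$, the matrix norm $\|Y\|=n\max_{a,b}|Y_{ab}|\,\varepsilon^{-d_{ab}}$ dominates the operator norm. It is submultiplicative, by the triangle inequality. Let $A_r=\{e^Y;\ Y\in so(n),\ \|Y\|\le r\}$ and $A=A_{0.1}$. The series for $\exp$ and $\log$ show that $AA\subset A_{0.3}$. In exponential coordinates, both $\mu(A)$ and $\mu(A_{0.3})$ are of order $\prod_{a<b}\varepsilon^{d_{ab}}$. Likewise the Haar measure $\mu_i(A\cap G_i)$ is at least a constant times the same product restricted to pairs inside a block of $\cB_i$.

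Each coset $uG_i$ with $u\in A$ meets $AA$ in a set containing $u(A\cap G_i)$. Hence $\mu(AG_i)\,\mu_i(A\cap G_i)\le\mu(A_{0.3})$. Take for $f_i$ the indicator function of $AG_i$, so that the left-hand side of \eqref{eq:BL} is at least $\mu(A)$, and let $\varepsilon\to0$.
\end{proof}

Condition \eqref{eq:old} is \eqref{eq:metric} with the triangle inequality for $d$ dropped. We expect \eqref{eq:metric} to imply \eqref{eq:BL} for all partitions, but \emph{we have not proved this}. It is true for intervals, since \eqref{eq:cut} is \eqref{eq:metric} for the pseudometrics of the cuts $\{1,\dots,k\}$. We end with a second case.

For a bounded probability density $f$ on $SO(n)$ and a closed subgroup $H$, let $D(H)$ be the entropy of the marginal $f_H$ on $SO(n)/H$. Put $D=\int f\log f\,d\mu$, $E(B)=D-D(SO(B))$ and $E_{ab}=E(\{a,b\})$. Given rates $\theta_{ab}\ge0$ for the rotations in coordinate planes, the entropy factorization constant $\chi(\theta)$ of Kac's walk is the largest $\chi$ such that
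$$\chi\,D\le\sum_{a<b}\theta_{ab}E_{ab}\qquad\text{for all }f.$$
Condition \eqref{eq:old} gives $\chi(\theta)\ge\min\theta_{ab}$, which vanishes unless the graph of positive rates is complete. Let $\phi(\theta)$ be the infimum of $\sum\theta_{ab}d_{ab}/\sum d_{ab}$ over non-zero pseudometrics.

\begin{theorem}\label{th:kac}
For $n\ge3$ and all rates,
$$\frac n{2(n-1)}\,\phi(\theta)\le\chi(\theta)\le\phi(\theta).$$
If the positive rates form a spanning tree, in which the edge $e$ separates $n_e$ vertices from the others, then
$$\chi(\theta)=\phi(\theta)=\min_e\frac{\theta_e}{n_e(n-n_e)} .$$
\end{theorem}

\begin{proof}
Let $\Theta=\sum\theta_{ab}$, which we may assume positive, and $\chi=\chi(\theta)$. By definition $\sum\theta_{ab}D(SO(\{a,b\}))\le(\Theta-\chi)D$, and this forces $\Theta>\chi$. By duality it is an inequality \eqref{eq:BL} with $w_{ab}=(\Theta-\theta_{ab})/(\Theta-\chi)$. Proposition~\ref{prop:metric} gives $\chi\le\phi$.

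For the lower bounds we use that, if $H_0\subset H$ and $H'$ act on disjoint sets of coordinates, then
\begin{equation}\label{eq:comm}
D(H_0H')-D(HH')\le D(H_0)-D(H).
\end{equation}
Indeed the right-hand side is the relative entropy of $f_{H_0}$ with respect to $f_H$, and averaging over $H'$ decreases it. For $v\in B$, let $E(v,B)=E(B)-E(B\setminus v)$. We claim that
\begin{align}
E(v,B)&\le(|B|-1)E_{vv'}+E(v',B\setminus v)&&\text{if }v'\in B\setminus v,\label{eq:leaf}\\
E(v,B_1\cup B_2)&\le E(v,B_1)+E(v,B_2)&&\text{if }B_1\cap B_2=\{v\}.\label{eq:branch}
\end{align}
In both cases we apply an entropy inequality to the conditional laws of $f_{H_0}$ on the cosets of $SO(B)$, for suitable subgroups $H_0\subset H_j\subset SO(B)$. We write $x_j=D(H_j)-D(SO(B))$.

Inequality \eqref{eq:leaf} is trivial if $|B|=2$. If $N=|B|\ge3$, take $H_0=SO(B\setminus\{v,v'\})$, $H_1=SO(B\setminus v)$ and $H_2=SO(\{v,v'\})H_0$. Theorem~\ref{th:SO}, with the exponents of \eqref{eq:flag} for a line in a plane, gives $2x_1+(N-1)x_2\le Nx_0$. Equivalently, $x_1\le(N-1)(x_0-x_2)+(x_0-x_1)$. Now $x_1=E(v,B)$ and $x_0-x_1=E(v',B\setminus v)$, while $x_0-x_2\le E_{vv'}$ by \eqref{eq:comm}.

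For \eqref{eq:branch}, let $B=B_1\cup B_2$ and $H_0=SO(B_1\setminus v)SO(B_2\setminus v)$. Take $H_1=SO(B_1)SO(B_2\setminus v)$, $H_2=SO(B_1\setminus v)SO(B_2)$ and $H_3=SO(B\setminus v)$. Each pair of indices is separated by at most two of the three corresponding partitions. So the theorem of \cite{BCLM} gives $x_1+x_2+x_3\le2x_0$, that is $x_3\le(x_0-x_1)+(x_0-x_2)$. We conclude by \eqref{eq:comm}.

Let $\mathcal T$ be any spanning tree, and $d^{\mathcal T}$ its path pseudometric for the edge lengths $E_{ab}$. For every subtree $B$ and $v\in B$ we have $E(v,B)\le\sum_{b\in B}d^{\mathcal T}_{vb}$. This follows by induction on $|B|$, from \eqref{eq:leaf} if $v$ is a leaf of $B$ and from \eqref{eq:branch} otherwise. Removing leaves one at a time, we obtain
\begin{equation}\label{eq:tree}
D\le\sum_{a<b}d^{\mathcal T}_{ab}=\sum_{e\in\mathcal T}n_e(n-n_e)\,E_e .
\end{equation}
If the positive rates form the tree $\mathcal T$, this gives $\chi\ge\min_e\theta_e/(n_e(n-n_e))$. Testing on the cuts defined by the edges shows that this minimum is at least $\phi$.

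In general we use an argument of Wong \cite{Wo}. Let $d$ be the shortest path pseudometric of the complete graph with lengths $E_{ab}$. Let $v$ minimize $\sum_bd_{vb}$, and let $\mathcal T$ be a tree of shortest paths from $v$. Then $d^{\mathcal T}_{ab}\le d_{av}+d_{vb}$, so \eqref{eq:tree} gives
$$D\le(n-1)\sum_bd_{vb}\le\frac{2(n-1)}n\sum_{a<b}d_{ab}.$$
Finally $\phi(\theta)\sum d_{ab}\le\sum\theta_{ab}d_{ab}\le\sum\theta_{ab}E_{ab}$.
\end{proof}

\end{document}
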